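\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\PSL}{\operatorname{PSL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Weierstrass's theorem and M\"obius-invariant random holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Slutsky, Sodin, and Wennman showed that an entire function with prescribed non-periodic zeros can be chosen measurably and compatibly with translations. We solve the corresponding problem for invariant measures on the hyperbolic plane, where the symmetry group is not amenable. Every M\"obius-invariant point process, in particular the Poisson process, is the zero set of a M\"obius-invariant random holomorphic function. We also determine all probability measure preserving actions of $\PSL_2(\R)$ with discrete stabilizers for which an equivariant Weierstrass theorem holds. The only exceptions come from quotient surfaces which are compact, or which have two ends and no cusps. In all other cases we also solve the equivariant Mittag-Leffler problem in every even weight and Poisson's equation, with no moment assumptions.
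\end{abstract}
\maketitle

\section{Introduction and statement of results}

Holomorphic functions with prescribed zeros are easy to construct, but the classical constructions single out a base point and so destroy any symmetry of the data. In this paper we ask when the symmetry can be kept, for data on the upper half-plane $\H$ whose distribution is invariant under $G:=\PSL_2(\R)$.

For data that are periodic under a Fuchsian group $\Gamma$, the answer has long been known. If $\Gamma\backslash\H$ is compact, then invariant holomorphic functions are constant, and the principal parts of meromorphic forms of weight $k$ are constrained by the holomorphic forms of weight $2-k$. Petersson \cite{Pe} made this duality explicit by means of Poincar\'e series. If $\Gamma\backslash\H$ is not compact and no growth condition is imposed, then the constraints disappear, by work of Behnke and Stein \cite{BS} and Florack \cite{Fl}.

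The study of invariance in distribution goes back to Weiss \cite{We}, who found non-constant random entire functions with translation-invariant law. Their growth was investigated by Buhovsky, Gl\"ucksam, Logunov, and Sodin \cite{BGLS}. Slutsky, Sodin, and Wennman \cite{SSW1,SSW2} then showed that the zeros may be prescribed: there is a measurable map, commuting with translations, which sends a non-periodic divisor on $\C$ to an entire function with that divisor. They also showed that periodic divisors cannot in general be included. These constructions apply Runge's theorem along an equivariant exhaustion of the plane by nested families of bounded sets. Such exhaustions reflect the amenability of the translation group, and they do not exist for free probability measure preserving actions of $G$.

The picture for $\H$ is far less complete. Invariant measures on holomorphic functions were recently studied by Ivrii and Kreitner \cite{IK}, following a problem posed by Sodin. Certain determinantal processes are zero sets of random holomorphic functions (see \cite{FGHZ,PV}), but the laws of these functions are only invariant up to a multiplier. To our knowledge, it was not known whether the Poisson process is the zero set of an invariant random holomorphic function. Our first result answers this question for all point processes, by which we mean random locally finite sets with multiplicities.

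\begin{theorem}\label{thm:process}
For every $G$-invariant point process on $\H$, there is a random holomorphic function $F\not\equiv0$ whose zeros are distributed as this process and for which $F\circ\gamma$ has the same law as $F$ for every $\gamma\in G$.
\end{theorem}

\begin{remark}
If the process is non-empty with positive probability, then necessarily $\E\log^+|F(i)|=\infty$. Otherwise the means of the subharmonic function $\log(1+|F|^2)$ over circles about $i$ would have the same finite expectation as its value at $i$, and $F$ would almost surely be constant. Hence $F$ cannot be obtained from a series converging in mean.
\end{remark}

A finer question is whether $F$ can be chosen without additional randomness. To treat it, fix a Borel action of $G$ on a standard probability space $(\Omega,\P)$ which preserves $\P$. We assume throughout that the stabilizers $\Gamma_\omega$ of the points $\omega\in\Omega$ are discrete. Put $S_\omega:=\Gamma_\omega\backslash\H$, and let $e_\omega(z)$ be the order of the stabilizer of $z$ in $\Gamma_\omega$. We say that $S_\omega$ has a cusp if $\Gamma_\omega$ contains a parabolic element. For $k\in2\Z$, a Borel function $F$ on $\Omega\times\H$ is \emph{equivariant of weight $k$} if
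$$
F(\gamma\omega,\gamma z)=(cz+d)^kF(\omega,z)\qquad\text{for all }\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G.
$$
The weight is zero if none is mentioned. Words such as holomorphic and smooth refer to the variable $z=x+iy$, and invariant null subsets of $\Omega$ may always be discarded. An \emph{equivariant divisor} is an equivariant function $D$ with values in $\Z$ such that each $D(\omega,\cdot)$ has locally finite support.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item[\rm(1)] Almost surely, $S_\omega$ has a cusp or its number of ends is neither $0$ nor $2$.
\item[\rm(2)] There is an equivariant holomorphic function which is almost surely non-constant.
\item[\rm(3)] For every $k\in2\Z$, every equivariant divisor $D$ satisfying $D(\omega,z)\equiv-\frac k2\pmod{e_\omega(z)}$ is the divisor of an equivariant meromorphic function of weight $k$.
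\end{enumerate}
\end{theorem}

\begin{remarks}
\leavevmode
\begin{enumerate}
\item The congruence in (3) is the usual necessary condition at elliptic fixed points. For free actions it is empty, and (1) holds because $\H$ has one end.
\item The obstruction from two ends cannot be seen on an individual surface. Let the fundamental group of a compact hyperbolic surface act on $(\R/\Z)^r$ through a surjection onto $\Z^r$ and irrational rotations of the factors, and induce this action to $G$. Each $S_\omega$ is then an open Riemann surface, namely a $\Z^r$-cover of the compact one. Statement (3) is false for $r=1$ and true for $r\geq2$.
\end{enumerate}
\end{remarks}

Taking for $\Omega$ the space of divisors itself, we obtain the hyperbolic counterpart of the measurable Weierstrass theorem of \cite{SSW2}, with periodic divisors included.

\begin{corollary}\label{cor:map}
Let $\P$ be a $G$-invariant probability measure on the non-zero divisors $D\geq0$ on $\H$. A Borel map $W$ to holomorphic functions, defined on an invariant set of full measure and satisfying
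$$
\operatorname{div}W(D)=D,\qquad W(\gamma D)=W(D)\circ\gamma^{-1},
$$
exists if and only if condition {\rm(1)} of Theorem \ref{thm:main} holds and, almost surely, $e_D(z)\mid D(z)$ for all $z$. In particular, it exists for the Poisson process.
\end{corollary}

These results rest on the surjectivity of the Maass lowering operator, which we normalize as $L:=y^2\frac{\partial}{\partial\overline z}$. It lowers the weight by $2$.

\begin{theorem}\label{thm:lowering}
Assume condition {\rm(1)} of Theorem \ref{thm:main} and let $k\in2\Z$. For every smooth equivariant function $g$ of weight $k-2$, there is a smooth equivariant function $u$ of weight $k$ with $Lu=g$.
\end{theorem}

For the last statement, a \emph{system of principal parts of weight $k$} is an equivariant locally finite set $P(\omega)\subset\H$ with a Borel family of principal parts $p_{\omega,a}$ at the points $a\in P(\omega)$, such that $p_{\gamma\omega,\gamma a}|_k\gamma-p_{\omega,a}$ is always holomorphic at $a$. Here $(\phi|_k\gamma)(z):=(cz+d)^{-k}\phi(\gamma z)$.

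\begin{corollary}\label{cor:ML}
Assume condition {\rm(1)} of Theorem \ref{thm:main}.
\begin{enumerate}
\item[\rm(1)] Every system of principal parts of weight $k\in2\Z$ is that of an equivariant meromorphic function of weight $k$.
\item[\rm(2)] Every equivariant Borel family of positive Radon measures on $\H$ is the family of Riesz measures of an equivariant subharmonic function.
\end{enumerate}
\end{corollary}

Instead of exhausting $\H$ by bounded sets, we solve $Lu=g$ outside a decreasing sequence of sparse open sets, all of whose components run to infinity. The forms of weight $2-k$ that could obstruct the passage from one set to the next vanish by analytic continuation. The sets are built from the one-ended forests of Conley, Gaboriau, Marks, and Tucker-Drob \cite{CGMT}. The analysis adapts H\"ormander's weighted estimate \cite{Ho} and the duality proof of the Behnke--Stein theorem (see Chapter 3 of \cite{Fo}) to spaces of equivariant functions, with Poincar\'e series in the role of test functions. Poincar\'e series were used earlier by Ghys \cite{Gh} to construct meromorphic functions on laminations.

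We proceed as follows. Section \ref{sec:Poincare} introduces the spaces of equivariant functions and the Poincar\'e series. The sparse open sets are constructed in Section \ref{sec:forests}. Section \ref{sec:lowering} contains the proofs of Theorem \ref{thm:lowering} and Corollary \ref{cor:ML}. In Section \ref{sec:zeros}, we pass from poles to zeros, treat surfaces with two ends, and deduce the remaining results.

\section{Equivariant functions and Poincar\'e series}\label{sec:Poincare}

\subsection{Notation and mass transport}
We write $d$ for the hyperbolic distance, $B(z,r)$ for the open hyperbolic disc, $d\mu:=y^{-2}dx\,dy$, and $\Delta:=4y^2\frac{\partial^2}{\partial z\partial\overline z}$. For $a\in\H$, let $X_a(z):=\frac{z-a}{z-\overline a}$. Then $|X_a(z)|=\tanh(d(a,z)/2)$, and $X_{\gamma a}(\gamma z)/X_a(z)$ is independent of $z$.

A family of sets is called equivariant if its indicator function is. We often omit $\omega$ from the notation. Sums, maxima, and choices over countable equivariant sets preserve Borel measurability by the Lusin--Novikov theorem, and we use this without comment.

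If $F\geq0$ is equivariant, then $\E F(z)$ does not depend on $z$. Hence, for every Borel function $\phi\geq0$ on $\H$,
\begin{equation}\label{eqn:Fubini}
\E\int_\H F\phi\,d\mu=\E F(i)\int_\H\phi\,d\mu.
\end{equation}
Any two points of $\H$ are interchanged by an element of $G$. This gives the mass transport principle (compare \cite{BeSch}): if $T\geq0$ is a Borel function on $\Omega\times\H\times\H$ which is invariant under the diagonal action, then
\begin{equation}\label{eqn:MTP}
\E\int_\H T(i,z)\,d\mu(z)=\E\int_\H T(z,i)\,d\mu(z).
\end{equation}

We also need a rule for breaking ties. Fix a Borel injection $\iota:\Omega\to\R$. For $z\neq w$, let $\gamma_{z,w}\in G$ be the unique element sending $z$ to $i$ and $w$ to a point $it$ with $t>1$. Let $W\not\subset\{z\}$ be a locally finite $\Gamma_\omega$-invariant set. Among the points $w\in W\setminus\{z\}$ nearest to $z$, we call those which minimize $\iota(\gamma_{z,w}\omega)$ the \emph{preferred neighbors} of $z$ in $W$. This notion is equivariant. If $w$ and $w'$ are both preferred, then $\gamma_{z,w}^{-1}\gamma_{z,w'}$ lies in $\Gamma_\omega$, fixes $z$, and sends $w'$ to $w$. Thus $z$ has exactly $e_\omega(z)$ preferred neighbors.

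\subsection{Poincar\'e series}
Let $\mathcal H_k$ be the Hilbert space of equivariant functions $F$ of weight $k$ with $\|F\|^2:=\E|F(i)|^2<\infty$, modulo those of norm zero. Since $y^k|F|^2$ has weight zero, \eqref{eqn:Fubini} shows that such an $F$ is almost surely in $L^2_{\rm loc}(\H)$. It also shows that a convergent sequence in $\mathcal H_k$ has a subsequence which almost surely converges in $L^2_{\rm loc}(\H)$. The map $F\mapsto y^k\overline F$ is an antilinear isometry from $\mathcal H_k$ onto $\mathcal H_{-k}$, so these spaces are dual under
$$
(F_1,F_2):=\E\left(F_1(i)F_2(i)\right).
$$

Normalize the Haar measure on $G$ so that its image under $\gamma\mapsto\gamma i$ is $\mu$. For a bounded Borel function $\xi$ on $\Omega$ and $\phi\in C_c^\infty(\H)$, define the continuous Poincar\'e series
$$
\mathcal P_k(\xi,\phi)(\omega,z):=\int_G\xi(\gamma\omega)\left(\phi|_k\gamma\right)(z)\,d\gamma.
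$$

\begin{lemma}\label{lem:Poincare}
\leavevmode
\begin{enumerate}
\item[\rm(1)] We have $\mathcal P_k(\xi,\phi)\in\mathcal H_k$ and $L\mathcal P_k(\xi,\phi)=\mathcal P_{k-2}(\xi,L\phi)$.
\item[\rm(2)] For $F\in\mathcal H_{-k}$, we have
$$
\left(F,\mathcal P_k(\xi,\phi)\right)=\E\left(\xi\int_\H F\phi\,d\mu\right).
$$
\item[\rm(3)] Let $A$ be an equivariant set. If $\xi(\omega)=0$ whenever $A(\omega)$ meets the support of $\phi$, then $\mathcal P_k(\xi,\phi)$ vanishes on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Equivariance follows from the right invariance of Haar measure. For $z$ in a compact set, the integral runs over a compact subset of $G$. Hence it is bounded at $z=i$ and may be differentiated under the integral sign. Now use $L(\phi|_k\gamma)=(L\phi)|_{k-2}\gamma$.

\noindent
(2) We have $F(\omega,i)(\phi|_k\gamma)(i)=F(\gamma\omega,\gamma i)\phi(\gamma i)$. As $\P$ is invariant, the left-hand side unfolds to $\int_G\E(\xi F(\gamma i))\phi(\gamma i)\,d\gamma$.

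\noindent
(3) If $z\in A(\omega)$, then $\gamma z\in A(\gamma\omega)$, so $\xi(\gamma\omega)\phi(\gamma z)=0$ for all $\gamma$.
\end{proof}

\section{One-ended forests and sparse open sets}\label{sec:forests}

\subsection{Construction of a forest}
We call a map $s$ from a set to itself \emph{escaping} if, for every $v$, only finitely many pairs $(w,j)$ with $j\in\N_0$ satisfy $s^j(w)=v$. Such a map has no periodic points. The goal of this subsection is the following.

\begin{proposition}\label{prop:forest}
There is an equivariant locally finite set $V\subset\H$, containing no elliptic fixed points of $\Gamma_\omega$, such that the discs $B(v,1)$ with $v\in V$ cover $\H$. If condition {\rm(1)} of Theorem \ref{thm:main} holds, then there is also an equivariant escaping map $s:V\to V$ with $d(v,s(v))<2$ for all $v$.
\end{proposition}

We quote two results for the proof. The first is due to Kechris \cite{Ke}, and the second to Conley, Gaboriau, Marks, and Tucker-Drob (see Section 2 of \cite{CGMT}). A Borel graph is \emph{measure preserving} if every Borel partial bijection that moves vertices within their components preserves the measure.

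\begin{theorem}\label{thm:quoted}
\leavevmode
\begin{enumerate}
\item[\rm(1)] For a Borel action of a second countable locally compact group on a standard Borel space, there are a Borel set $C$ meeting every orbit and a neighborhood $U$ of the identity such that $U\omega\cap C=\{\omega\}$ for all $\omega\in C$.
\item[\rm(2)] Consider a locally finite measure preserving Borel graph on a standard probability space. If almost every component is infinite and does not have exactly two ends, then, off an invariant null set, the graph has a Borel spanning subforest all of whose components are one-ended.
\end{enumerate}
\end{theorem}

In (2), sending each vertex to its neighbor in the direction of the end of its tree defines a Borel escaping map.

\begin{proof}[Proof of Proposition \ref{prop:forest}]
Take $C\subset\Omega$ as in Theorem \ref{thm:quoted} (1). Because $\Gamma_\omega$ is discrete, the non-empty set $\Lambda(\omega):=\{\gamma\in G:\gamma^{-1}\omega\in C\}$ is locally finite. Let $(z_j)$ be a dense sequence in $\H$, and let $W_j(\omega)$ be $\Lambda(\omega)z_j$ with the elliptic fixed points removed. The sets $W_j$ are equivariant and locally finite, and their union is dense. Let $W_j'$ consist of the points of $W_j$ at distance at least $\frac12$ from $W_1'\cup\dots\cup W_{j-1}'$. A compact set meets only finitely many $W_j'$, so $V:=\bigcup_jW_j'$ has the required properties.

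We next pass to a graph. The quotient $G\backslash(\Omega\times\H)$ is the quotient of $\Omega$ by the compact stabilizer of $i$, so it is a standard Borel space. Let $Y$ be the Borel set of classes $[\omega,v]$ with $v\in V(\omega)$, and join distinct classes $[\omega,v]$ and $[\omega,v']$ if $d(v,v')<2$. This is a locally finite Borel graph whose components are the sets $\Gamma_\omega\backslash V(\omega)$. Such a component is the intersection graph of a locally finite cover of $S_\omega$ by connected, relatively compact open sets. It therefore has the same number of ends as $S_\omega$.

Every Borel map on $Y$ which moves vertices within their components lifts to an equivariant map on $V$: if the class of $v$ is moved, send $v$ to its unique preferred neighbor in the image class. Partial bijections lift to partial bijections, because $\Gamma_\omega$ acts freely on $V(\omega)$. Let $K(z)$ be the disc of area $1$ centered at $z$, whose radius is less than $1$, and define a measure on $Y$ by
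$$
\nu(E):=\E\,\#\left\{v\in V\cap K(i):[\omega,v]\in E\right\}.
$$
For the lift $\theta$ of a partial bijection, apply \eqref{eqn:MTP} to $T(z,w):=\sum_v1_{K(v)}(z)1_{K(\theta(v))}(w)$, the sum running over the domain of $\theta$. This shows that the graph preserves $\nu$. A $\nu$-null union of components corresponds to a $\P$-null set of $\omega$.

The measure $\nu$ may be infinite. However, the set $Y_m$ of classes with $\#(V\cap B(v,2))\leq m$ satisfies $\nu(Y_m)\leq m$, and these sets exhaust $Y$. After splitting $\Omega$ into countably many invariant Borel sets, we may assume that a fixed $Y_m$ meets every component. Fix a Borel linear order on $Y$, by which all remaining choices are made. Assign each vertex to the least of its nearest vertices in $Y_m$. This partitions the graph into connected \emph{cells}, indexed by $Y_m$. We give each cell a spanning tree of shortest paths to its root in $Y_m$. There are two kinds of components.

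Suppose first that a component contains an infinite cell. Inside each infinite cell, send a vertex with finitely many descendants to its parent, and send any other vertex to a child with infinitely many descendants. This map is escaping. Indeed, it has no periodic points, and a vertex $v$ can only be reached from the path joining the root to $v$ and from the finite subtrees attached to this path. To each finite cell, assign as its successor an adjacent cell which is closer to the set of infinite cells in the adjacency graph of cells. Every finite cell then leads to an infinite one. Since $\nu(Y_m)<\infty$ and the graph preserves $\nu$, almost every infinite cell is reached from only finitely many cells.

Suppose next that all cells of a component are finite. Then $S_\omega$ has no cusp. For a small neighborhood of a cusp contains infinitely many vertices, none of which lies in $Y_m$ and only finitely many of which have a neighbor outside it. These vertices would belong to finitely many cells. Hence, by condition (1), the adjacency graph of cells is infinite and does not have two ends. On the union of all such components it is a locally finite measure preserving graph, with vertex set contained in $Y_m$. Theorem \ref{thm:quoted} (2) provides an escaping map which assigns an adjacent successor to each cell.

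In both cases, choose an edge from each finite cell to its successor. Move each vertex of the cell one step along the tree towards this edge, and move the initial vertex of the edge across it. We obtain an escaping map on $Y$ along edges of the graph. Its lift $s$ satisfies $d(v,s(v))<2$. For given $v$, the equation $s^j(w)=v$ bounds $j$ and hence $d(w,v)$, so $s$ is escaping.
\end{proof}

\subsection{Sparse open sets}
The forest allows us to enclose the places where a given function is large in sets of the following kind.

\begin{lemma}\label{lem:sets}
Assume condition {\rm(1)} of Theorem \ref{thm:main}, and let $H\geq0$ be continuous and equivariant. Then there are equivariant sets $V_1\supset V_2\supset\cdots$ contained in $V$ and constants $R_n$, independent of $\omega$, such that the sets $A_n:=\bigcup_{v\in V_n}B(v,1)$ almost surely have the following properties.
\begin{enumerate}
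\item[\rm(1)] Every connected component of $A_n$ meets $A_{n+1}$.
\item[\rm(2)] Every compact set is disjoint from $A_n$ for all large $n$.
\item[\rm(3)] Every point of $\H$ is within distance $R_n$ of $V_n$.
\item[\rm(4)] We have $H\leq n$ outside $A_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an equivariant function $m:V\to\N_0$, put
$$
m^*(v):=\max\left\{m(w)+j:s^j(w)=v\right\}.
$$
This is finite, and we have $m^*\geq m$ and $m^*(s(v))\geq m^*(v)+1$. Start with $m(v):=\lceil\sup_{B(v,1)}H\rceil$. The sets $E_n:=\{v:m^*(v)\geq n\}$ are non-empty, so there are constants $r_n$ with $\P(d(i,E_n)>r_n)\leq2^{-n}$. By the Borel--Cantelli lemma, almost surely each $v\in V$ satisfies $d(v,E_n)\leq r_n+n$ for all large $n$. We may thus define the equivariant function
$$
h(v):=\max\left(\{m^*(v)\}\cup\{n:d(v,E_n)>r_n+n\}\right)
$$
and set $V_n:=\{v:h^*(v)\geq n\}$.

If $v\in V_n$, then $s(v)\in V_{n+1}$ and $B(s(v),1)$ meets $B(v,1)$, which gives (1). Property (2) holds because $V$ is locally finite and $h^*$ is finite. Each $v\in V$ either lies in $V_n$ or is within distance $r_n+n$ of $E_n\subset V_n$, so (3) holds with $R_n:=r_n+n+1$. Finally, a point outside $A_n$ lies in a disc $B(v,1)$ with $m(v)\leq h^*(v)<n$, which gives (4).
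\end{proof}

\section{The lowering operator and the proof of Theorem \ref{thm:lowering}}\label{sec:lowering}

Fix $k$ and $g$ as in Theorem \ref{thm:lowering}, and apply Lemma \ref{lem:sets} with $H:=y^{\frac k2-1}|g|$. We test the equation $Lu=g$ against the spaces
$$
\mathcal V_n:=\left\{b\in\mathcal H_{2-k}:\ Lb\in\mathcal H_{-k},\ b=0\text{ on }A_n\right\},
$$
where $Lb$ is taken in the sense of distributions on $\H$ for almost every $\omega$. Note that $\mathcal V_n\subset\mathcal V_{n+1}$.

\subsection{An estimate in weight $2-k$}
The space $\mathcal H_{2-k}$ may contain non-zero holomorphic functions, so $L$ need not be bounded below on it. Vanishing on $A_n$ removes this difficulty, however sparse $A_n$ is.

\begin{proposition}\label{prop:estimate}
For every $n$, there is a constant $C_n$ such that $\|b\|\leq C_n\|Lb\|$ for all $b\in\mathcal V_n$. Moreover, $L\mathcal V_n$ is closed in $\mathcal H_{-k}$.
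\end{proposition}

The proof uses a bounded weight which is strongly subharmonic away from $A_n$.

\begin{lemma}\label{lem:weight}
For every $n$, there is a smooth equivariant real function $\psi$, bounded on $\Omega\times\H$, with $\Delta\psi\geq8+|k|$ outside $A_n$.
\end{lemma}

\begin{proof}
Choose $\eta\in C_c^\infty((0,\infty))$ with $\eta'\leq0$ on $[\frac12,\infty)$ and $\eta'<0$ on $[\frac12,R_n+1]$, and set $\varphi(r):=\int_r^\infty\frac{\eta(t)}{\sinh t}dt$. The function $z\mapsto\varphi(d(z,w))$ is smooth and compactly supported, and its Laplacian at distance $r$ from $w$ is $-\eta'(r)/\sinh r$. With $U:=\bigcup_{v\in V_n}B(v,\frac12)$, put
$$
\psi_0(z):=\int_U\varphi(d(z,w))\,d\mu(w).
$$
This function is smooth, equivariant, and uniformly bounded. If $z\notin A_n$, then $d(z,w)\geq\frac12$ for all $w\in U$. Moreover, by Lemma \ref{lem:sets} (3), $U\cap B(z,R_n+1)$ contains a disc of radius $\frac12$. Hence $\Delta\psi_0(z)$ is at least a positive constant independent of $\omega$ and $z$, and a multiple of $\psi_0$ has the required properties.
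\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
For a smooth real function $\Phi$ and $\beta\in C_c^\infty(\H)$, we have the one-variable case of H\"ormander's inequality,
\begin{equation}\label{eqn:Carleman}
\int_\H\Phi_{z\overline z}\,|\beta|^2e^\Phi\,dx\,dy\leq\int_\H\left|\beta_{\overline z}\right|^2e^\Phi\,dx\,dy.
\end{equation}
Indeed, the operator $M:=\partial_{\overline z}-\frac12\Phi_{\overline z}$ satisfies $M^*M-MM^*=\Phi_{z\overline z}$ and $M(e^{\Phi/2}\beta)=e^{\Phi/2}\beta_{\overline z}$. By mollification, \eqref{eqn:Carleman} holds for all compactly supported $\beta$ with $\beta,\beta_{\overline z}\in L^2$.

Let $\rho(z):=y/|z+i|^2$. Then $\int_\H\rho^2d\mu<\infty$ and $\Delta\log\rho=\Delta\log y=-1$. We choose $e^\Phi:=y^{2-k}\rho^2e^\psi$, so that $\Delta\Phi=\Delta\psi+k-4\geq4$ outside $A_n$. For compactly supported $\beta$ vanishing on $A_n$, \eqref{eqn:Carleman} gives
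\begin{equation}\label{eqn:weighted}
\int_\H y^{2-k}|\beta|^2\rho^2e^\psi\,d\mu\leq\int_\H y^{-k}|L\beta|^2\rho^2e^\psi\,d\mu.
\end{equation}

Now let $b\in\mathcal V_n$. By \eqref{eqn:Fubini}, both sides of \eqref{eqn:weighted} are almost surely finite for $\beta=b$. Take smooth compactly supported functions $0\leq\chi_R\leq1$, equal to $1$ on $B(i,R)$, with $y|\partial_{\overline z}\chi_R|\leq1$. We have $L(\chi_Rb)=\chi_RLb+bL\chi_R$, and $y^{-k}|bL\chi_R|^2$ is at most $y^{2-k}|b|^2$ and vanishes on $B(i,R)$. Applying \eqref{eqn:weighted} to $\chi_Rb$ and letting $R\to\infty$, we find that \eqref{eqn:weighted} almost surely holds for $b$. Taking expectations and using \eqref{eqn:Fubini} gives the estimate with $C_n:=e^{\sup|\psi|}$.

Finally, suppose that $b_j\in\mathcal V_n$ and that $Lb_j$ converges. By the estimate, $b_j$ converges to some $b\in\mathcal H_{2-k}$. Along a subsequence, both sequences almost surely converge in $L^2_{\rm loc}(\H)$. Hence $b\in\mathcal V_n$ and $Lb=\lim Lb_j$.
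\end{proof}

\subsection{Approximation}
Let $\Pi_n$ denote multiplication by the indicator function of $\H\setminus A_n$. By Lemma \ref{lem:sets} (4), we have $\Pi_ng\in\mathcal H_{k-2}$, so $(g,b)=(\Pi_ng,b)$ is defined for $b\in\mathcal V_n$. Our weak solutions outside $A_n$ are the elements of
$$
\mathcal S_n:=\left\{u\in\mathcal H_k:\ (u,Lb)=-(g,b)\text{ for all }b\in\mathcal V_n\right\}.
$$
The next proposition takes the place of Runge's theorem.

\begin{proposition}\label{prop:Runge}
The sets $\mathcal S_n$ are non-empty. For $u\in\mathcal S_n$ and $\varepsilon>0$, there exists $u'\in\mathcal S_{n+1}$ with $\|\Pi_n(u'-u)\|<\varepsilon$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:estimate}, $Lb\mapsto-(g,b)$ is a well-defined bounded functional on $L\mathcal V_n$. It is represented by an element of $\mathcal H_k$, which lies in $\mathcal S_n$.

Fix $u_0\in\mathcal S_{n+1}\subset\mathcal S_n$. Then $\mathcal S_{n+1}=u_0+\mathcal N$, where $\mathcal N\subset\mathcal H_k$ is the annihilator of $L\mathcal V_{n+1}$. We must show that $\Pi_n(u-u_0)$ lies in the closure of $\Pi_n\mathcal N$. By duality, it is enough to show that it is annihilated by every $a\in\mathcal H_{-k}$ which annihilates $\Pi_n\mathcal N$.

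For such an $a$, the function $\Pi_na$ annihilates $\mathcal N$. Since $L\mathcal V_{n+1}$ is closed, we have $\Pi_na=Lb$ for some $b\in\mathcal V_{n+1}$. Thus $Lb=0$ on $A_n$, and by Weyl's lemma $b$ is almost surely holomorphic there. It vanishes on the open set $A_{n+1}$, which meets every component of $A_n$. Therefore $b$ vanishes on all of $A_n$, that is, $b\in\mathcal V_n$. As $u$ and $u_0$ both lie in $\mathcal S_n$, we obtain
$$
\left(\Pi_n(u-u_0),a\right)=(u-u_0,Lb)=0,
$$
as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lowering} and Corollary \ref{cor:ML}}

\begin{proof}[Proof of Theorem \ref{thm:lowering}]
By Proposition \ref{prop:Runge}, there are $u_n\in\mathcal S_n$ with $\|\Pi_n(u_{n+1}-u_n)\|<2^{-n}$. For a compact set $K\subset\H$, \eqref{eqn:Fubini} gives
$$
\E\sum_{n\geq1}\left(\int_{K\setminus A_n}y^k|u_{n+1}-u_n|^2d\mu\right)^{\frac12}\leq\mu(K)^{\frac12}.
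$$
Almost surely $K\setminus A_n=K$ for large $n$. Hence $u_n$ almost surely converges in $L^2_{\rm loc}(\H)$ and almost everywhere. Let $u$ be the pointwise limit where this exists, and $0$ elsewhere. It is equivariant of weight $k$.

Let $\phi\in C_c^\infty(\H)$, and let $\Omega_n$ be the event that $A_n$ misses the support of $\phi$. For bounded $\xi$ supported on $\Omega_n$, Lemma \ref{lem:Poincare} (1) and (3) show that $\mathcal P_{2-k}(\xi,\phi)\in\mathcal V_n$. Inserting this into the definition of $\mathcal S_n$ and using Lemma \ref{lem:Poincare} (2), we get
$$
\E\left(\xi\int_\H\left(u_nL\phi+g\phi\right)d\mu\right)=0.
$$
The inner integral therefore vanishes almost surely on $\Omega_n$. These events increase to a set of full measure, so $\int_\H(uL\phi+g\phi)\,d\mu=0$ almost surely. Letting $\phi$ run through a countable dense set of test functions, we conclude that almost surely $Lu=g$ in the sense of distributions.

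By elliptic regularity, $u(\omega,\cdot)$ agrees almost everywhere with a smooth function. This representative is unique, hence equivariant, and it is Borel because it is the limit of the averages of $u$ over small discs.
\end{proof}

From now on, fix a smooth function $\lambda:[0,1]\to[0,1]$ which equals $1$ on $[0,0.85]$ and $0$ on $[0.9,1]$.

\begin{proof}[Proof of Corollary \ref{cor:ML}]
(1) Modulo functions holomorphic at $a$, the principal part at $a$ has a unique representative $\widetilde p_a(z)=(z-\overline a)^{-k}Q_a(1/X_a(z))$, where $Q_a$ is a polynomial without constant term. The slash operator preserves this shape. Hence the locally finite sum
$$
F_0(z):=\sum_{a\in P}\lambda\left(|X_a(z)|\right)\widetilde p_a(z)
$$
is equivariant of weight $k$. Near each point it is the sum of a smooth function and a meromorphic function with the prescribed principal part. Thus $LF_0$, computed on $\H\setminus P$, extends to a smooth equivariant function $g$ of weight $k-2$. If $Lu=g$, then $F_0-u$ is the desired function.

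\noindent
(2) Let $\sigma$ be the given measure, and put
$$
u_0(z):=\int_\H\lambda\left(|X_a(z)|\right)\log|X_a(z)|\,d\sigma(a).
$$
Then $(\Delta u_0)\mu=2\pi\sigma+g\mu$ for a smooth equivariant real function $g$. Theorem \ref{thm:lowering} gives $b$ of weight $2$ with $4Lb=-g$, and then $w$ of weight $0$ with $Lw=y^2\overline b$. We have $\partial_z\overline w=b$ and hence $\Delta\overline w=-g$. The function $u_0+\operatorname{Re}(w)$ has Riesz measure $\sigma$.
\end{proof}

\section{Prescribed zeros and the proofs of Theorems \ref{thm:process} and \ref{thm:main}}\label{sec:zeros}

\subsection{Functions with a given divisor}
As on an open Riemann surface (see Section 26 of \cite{Fo}), we first solve the problem with a smooth function by moving the divisor to infinity. The forest tells us how to do this equivariantly.

\begin{proposition}\label{prop:divisor}
Assume condition {\rm(1)} of Theorem \ref{thm:main}. Every equivariant divisor $D$ with $e_\omega(z)\mid D(\omega,z)$ is the divisor of an equivariant meromorphic function.
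\end{proposition}

\begin{proof}
If $0<d(a,b)<2$, then $|X_a(b)|<\tanh1<0.8$. We define
$$
\chi_{a,b}(z):=\left(1-\frac{X_a(b)}{X_a(z)}\right)^{-\lambda(|X_a(z)|)},
$$
using the principal branch for $|X_a(z)|>0.8$. Elsewhere the exponent is $-1$. Locally, $\chi_{a,b}$ is a nowhere vanishing smooth function times a meromorphic function, with a simple zero at $a$, a simple pole at $b$, and no other zeros or poles. It equals $1$ for $|X_a(z)|\geq0.9$, and $\chi_{\gamma a,\gamma b}(\gamma z)=\chi_{a,b}(z)$.

Take $V$ and $s$ from Proposition \ref{prop:forest}. For $a$ in the support of $D$, let $N(a)$ be the set of its $e_\omega(a)$ preferred neighbors in $V$. They are at distance less than $2$ from $a$, because a point at distance $1$ from $a$ lies in some $B(v,1)$. For $v\in V$, define the integers
$$
D'(v):=\sum_{a:\,v\in N(a)}\frac{D(a)}{e_\omega(a)},\qquad J(v):=\sum_{(w,j):\,s^j(w)=v}D'(w).
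$$
Both sums are finite, and
\begin{equation}\label{eqn:flow}
J(v)=D'(v)+\sum_{w:\,s(w)=v}J(w).
\end{equation}
Consider the equivariant product
$$
\Psi:=\prod_a\prod_{v\in N(a)}\chi_{a,v}^{D(a)/e_\omega(a)}\cdot\prod_{v\in V}\chi_{v,s(v)}^{J(v)}.
$$
On a compact set, only finitely many factors differ from $1$. The double product has divisor $D-D'$, and by \eqref{eqn:flow} the last product has divisor $D'$. Locally, $\Psi$ is therefore a nowhere vanishing smooth function times a meromorphic function with divisor $D$. It follows that $g:=L\Psi/\Psi$ extends to a smooth equivariant function of weight $-2$. By Theorem \ref{thm:lowering}, we have $g=Lu$ with $u$ smooth and equivariant, and $\Psi e^{-u}$ is meromorphic with divisor $D$.
\end{proof}

\subsection{Surfaces with two ends}
We turn to the obstruction, which is the analogue of the failure for periodic divisors found in \cite{SSW1}. It comes from the following bound on the mass of a subharmonic function.

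\begin{lemma}\label{lem:flux}
Suppose that $S=\Gamma\backslash\H$ has exactly two ends, and let $u$ be a smooth $\Gamma$-invariant subharmonic function. For $R,M>0$, let $Z$ be the set of $z\in S$ such that the closed ball of radius $R$ about $z$ separates the two ends and $|\nabla u|\leq M$ on the ball of radius $4R+1$ about $z$. Then
$$
\int_Z\Delta u\,d\mu\leq2M\mu\left(B(i,4R+1)\right).
$$
\end{lemma}

\begin{proof}
It suffices to bound the integral over a non-empty bounded Borel set $Z_0\subset Z$. Choose a maximal set of points $z_1,\dots,z_t\in Z_0$ with mutual distances at least $3R$. The closed balls $B_j$ of radius $R$ about these points are connected and disjoint. Let $U_j^+$ and $U_j^-$ be the components of $S\setminus B_j$ containing the first and the second end, respectively.

Suppose that $z_\ell\in U_j^+$, so that $B_\ell\subset U_j^+$. The set $S\setminus U_j^+$ is connected, misses $B_\ell$, and contains $U_j^-$. It therefore lies in $U_\ell^-$, and hence $U_\ell^+\subsetneq U_j^+$. Consequently, if $U_j^+$ is minimal under inclusion, then it contains no $z_\ell$. In the same way, some $U_{j'}^-$ contains no $z_\ell$.

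The set $E:=S\setminus(U_j^+\cup U_{j'}^-)$ is compact, contains every $z_\ell$, and has its boundary in $B_j\cup B_{j'}$. The function
$$
\chi:=\max\left(0,\min\left(1,3R+1-d(\cdot,E)\right)\right)
$$
is $1$-Lipschitz, has compact support, and equals $1$ on $Z_0$. Its gradient is supported within distance $4R+1$ of $\{z_j,z_{j'}\}$. Green's formula now gives
$$
\int_{Z_0}\Delta u\,d\mu\leq\int_S\chi\Delta u\,d\mu=-\int_S\nabla\chi\cdot\nabla u\,d\mu\leq2M\mu\left(B(i,4R+1)\right).
$$
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1). Proposition \ref{prop:divisor}, applied to the indicator function of $V$, gives a non-constant equivariant holomorphic function $f$. Its derivative has weight $2$, and its order at $z$ is congruent to $-1$ modulo $e_\omega(z)$. If $k$ and $D$ are as in (3), then Proposition \ref{prop:divisor} therefore gives an equivariant meromorphic function $F_0$ with divisor $D-\frac k2\operatorname{div}f'$. The function $(f')^{k/2}F_0$ has weight $k$ and divisor $D$. This proves (3).

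To see that (3) implies (2), take $k=0$ and let $D$ be the indicator function of $V$. The first part of Proposition \ref{prop:forest} provides this set without any hypothesis.

Finally, let $f$ be as in (2). By the maximum principle, $S_\omega$ is almost surely non-compact. Suppose that, with positive probability, $S_\omega$ has two ends and no cusp. On this event its area is infinite, since a non-compact quotient of finite area has a cusp. Put $u:=\log(1+|f|^2)$. The function $\Delta u\geq0$ vanishes only at the zeros of $f'$. By \eqref{eqn:Fubini}, almost surely $\Delta u(i)>0$ and $i$ is not an elliptic fixed point.

On the above event, let $Z(\omega)\subset\H$ be the preimage of the set in Lemma \ref{lem:flux}, and let $Z(\omega)$ be empty otherwise. We may choose $R,M\in\N$ such that $\P(i\in Z)>0$. Define
$$
T(z,w):=\begin{cases}\Delta u(w)&\text{if }w\in Z\text{ and }d(z,w)\leq d(z,\gamma w)\text{ for all }\gamma\in\Gamma_\omega,\\0&\text{otherwise.}\end{cases}
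$$
The condition on distances is symmetric in $z$ and $w$, and says that each lies in the Dirichlet domain centered at the other. Hence $\int_\H T(i,w)\,d\mu(w)$ is almost surely at most the constant in Lemma \ref{lem:flux}. On the other hand, $\int_\H T(z,i)\,d\mu(z)=\mu(S_\omega)\Delta u(i)=\infty$ almost surely on the event $i\in Z$. This contradicts \eqref{eqn:MTP}, and (1) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:map}]
There is no non-zero finite invariant measure on $\H$, so the support of $D$ almost surely has at least two points. The identity component of the closed group $\Gamma_D$ fixes these points, and hence $\Gamma_D$ is discrete. We may therefore apply Theorem \ref{thm:main} to the action on divisors.

If the stated conditions hold, then part (3) with $k=0$ yields $W$. Conversely, if $W$ exists, then $W(D)$ is non-constant, so part (2) holds. Since $W(D)$ is $\Gamma_D$-invariant, its order at $z$ is divisible by $e_D(z)$.

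For the Poisson process, the distances between pairs of points are almost surely distinct. An element of $\Gamma_D$ thus preserves every pair, and hence every point, so $\Gamma_D$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:process}]
Let $\Omega$ be the space of pairs consisting of the given process $D$ and an independent Poisson process of intensity $\mu$. The stabilizers are almost surely trivial, so condition (1) of Theorem \ref{thm:main} holds. Part (3) gives an equivariant holomorphic function $F$ with divisor $D$. Since $F(\omega,\gamma z)=F(\gamma^{-1}\omega,z)$ and $\P$ is invariant, $F\circ\gamma$ has the same law as $F$.
\end{proof}

\end{document}
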